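\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{exam}[theorem]{Example}
\newcommand{\N}{\mathcal N}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\Ha}{\mathcal H}
\newcommand{\ez}{\mathbb E}
\newcommand{\pz}{\mathbb P}
\newcommand{\rz}{\mathbb R}
\newcommand{\Ga}{\Gamma}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\rc}{\mathrm{rc}}
\allowdisplaybreaks

\title[A noncommutative Maurey--Pisier inequality]{A noncommutative Maurey--Pisier inequality and optimal Poincar\'e type inequalities}
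\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For a symmetric Markov semigroup on a finite von Neumann algebra satisfying $\Gamma_2\ge\alpha\Gamma$, we prove that a centered self-adjoint element $x$ is dominated in the convex order by $C\alpha^{-1/2}g\otimes\Gamma(x,x)^{1/2}$, where $g$ is a standard Gaussian variable and $C$ is an absolute constant. Up to the value of $C$, this is optimal for every convex function and every distribution of the gradient. It improves the constant in the $L_p$ Poincar\'e inequality of Junge and Zeng from order $p$ to order $\sqrt p$, and extends that inequality to all $1\le p<\infty$. For $p\ge3$ we also obtain an uncentered version with the best constant. The main tool is an iterated noncommutative obstacle problem. Applications include exponential integrability and a dimension free norm bound for random matrices.
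\end{abstract}
\maketitle

\section*{Introduction}
The Gaussian Poincar\'e inequality has a far-reaching extension due to Maurey and Pisier \cite{Pis}. If $\gamma$ is the standard Gaussian measure on $\rz^n$ and $g$ is a standard Gaussian variable, then
\begin{equation}\label{MP}
 \int\Phi\Big(f-\int f\,d\gamma\Big)d\gamma\le\ez\int\Phi\Big(\frac\pi2\,g\,|\nabla f|\Big)d\gamma
\end{equation}
for every convex function $\Phi$. This one estimate contains the $L_p$ Poincar\'e inequalities with constant $C\sqrt p$, Cheeger's inequality and exponential integrability. Its proof rotates two independent Gaussian vectors into each other. Extensions of the method, for instance to the discrete cube and the CAR algebra \cite{ELP} or to group measure spaces \cite{Ze}, rest on finding a substitute for the rotation. We show that positive curvature alone suffices, in the commutative and in the noncommutative setting.

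We work in the framework of Junge and Zeng \cite{JZ}. Let $\N$ be a von Neumann algebra with a normal faithful tracial state $\tau$. Let $T_t=e^{-tA}$ be a \emph{standard} semigroup, that is, a pointwise weak* continuous semigroup of normal, unital, completely positive, $\tau$-symmetric maps. We write $E$ for the conditional expectation onto its fixed point algebra. The gradient form is given by
\[
 2\Ga(x,y)=A(x^*)y+x^*A(y)-A(x^*y),\qquad \Ga(x)=\Ga(x,x).
\]
Throughout the paper $(T_t)$ is \emph{nc-diffusion}, which means that $\Ga(x)\in L_1(\N)$ for $x\in\Dom(A^{1/2})$. This is only a regularity assumption: every reversible Markov chain on a finite set satisfies it. For $\al>0$ and $K\ge1$, consider the estimate
\begin{equation}\label{GE}
 \Ga(T_tx)\le Ke^{-2\al t}\,T_t\Ga(x),\qquad x\in\Dom(A^{1/2}),\ t\ge0.
\end{equation}
The case $K=1$ is the integrated form of the Bakry--\'Emery criterion $\Ga_2\ge\al\Ga$; see \cite{BE} and \cite[Corollary 3.8]{JZ}. We call it the \emph{$\Ga_2$-condition}. Under \eqref{GE}, the main theorem of \cite{JZ} states that
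\begin{equation}\label{JZ}
 \|x-Ex\|_p\le C(K)\,\al^{-1/2}\min\big\{\sqrt p\,\|\Ga(x)^{1/2}\|_\infty,\ p\,\|\Ga(x)^{1/2}\|_p\big\}
\end{equation}
for self-adjoint $x$ and $2\le p<\infty$. The first bound has the Gaussian constant and the second has the natural norm. Our main result gives both at once, and it does so for every convex function.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. If $(T_t)$ satisfies the $\Ga_2$-condition, then
\begin{equation}\label{convex}
 \tau\big(\Phi(x-Ex)\big)\le\ez\,\tau\Big(\Phi\Big(\frac{C}{\sqrt\al}\,g\,\Ga(x)^{1/2}\Big)\Big)
\end{equation}
for every self-adjoint $x\in\Dom(A^{1/2})$ and every convex $\Phi:\rz\to\rz$. In particular,
\[
 \|x-Ex\|_p\le C\sqrt{p/\al}\,\|\Ga(x)^{1/2}\|_p,\qquad 1\le p<\infty.
\]
\end{theorem}

For any prescribed distribution of $\Ga(x)$ there is an example in which \eqref{convex}, with $C=1$, is an equality for all $\Phi$ (Example \ref{ou}). So only the constant can be improved. It cannot be the constant $\pi/2$ of \eqref{MP}, since necessarily $C\ge\sqrt{2\pi}$ (Example \ref{ce}).

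For moments, a shorter argument gives explicit constants and allows any $K$, as in \eqref{JZ}. Put $\kappa_p=p-1$ if $p=2$ or $p\ge3$, and $\kappa_p=2$ if $2<p<3$.

\begin{theorem}\label{mom}
Assume \eqref{GE}, and let $x\in\Dom(A^{1/2})\cap L_p(\N)$ be self-adjoint. Then
\begin{align}
 \|x-Ex\|_p&\le\frac\pi2\sqrt{\frac K\al}\,\|\Ga(x)^{1/2}\|_p, && 1\le p\le2,\label{low}\\
 \|x\|_p^2&\le\|Ex\|_p^2+\frac{K\kappa_p}{\al}\,\|\Ga(x)^{1/2}\|_p^2, && 2\le p<\infty.\label{high}
\end{align}
For $K=1$, the constant in \eqref{high} is best possible for $p=2$ and for every $p\ge3$.
\end{theorem}

We do not know the best $C$ in \eqref{convex}, whether \eqref{convex} persists for $K>1$, or whether \eqref{high} holds with $p-1$ in place of $\kappa_p$ for $2<p<3$.

In the next result, the first inequality is the exponential integrability of Bobkov and G\"otze \cite{BG} with the gradient inside the trace. An estimate of this form was left open in the noncommutative case in \cite{JZ}; see the discussion after Corollary 3.13 there. The others are the deviation and transportation inequalities of \cite{JZ}, now with the optimal constants. We write $\Prob(x\ge r)=\tau(1_{[r,\infty)}(x))$, and $W_1(\rho,\sigma)$ for the supremum of $|\tau((\rho-\sigma)x)|$ over bounded self-adjoint $x$ with $\Ga(x)\le1$.

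\begin{cor}\label{dev}
Assume the $\Ga_2$-condition. For self-adjoint $x\in\Dom(A^{1/2})$ and $r>0$,
\[
 \tau(e^{x-Ex})\le\tau\big(e^{C^2\Ga(x)/(2\al)}\big),\qquad
 \Prob(x-Ex\ge r)\le\exp\Big(-\frac{\al r^2}{2\|\Ga(x)\|_\infty}\Big).
\]
For $\rho\ge0$ with $\tau(\rho)=1$ we have $W_1(\rho,E\rho)\le\sqrt{2\tau(\rho\ln\rho)/\al}$.
\end{cor}

Theorem \ref{main} sees the whole spectrum of $\Ga(x)$. For random matrices this removes the dimension from the usual bound of order $\sigma_1\sqrt{\ln d}$.

\begin{cor}\label{mat}
Let an ergodic semigroup on a classical probability space satisfy the $\Ga_2$-condition, and let $F$ be a Hermitian $d\times d$ random matrix with entries in $\Dom(A^{1/2})$. Suppose that the $k$-th largest eigenvalue of $\Ga(F)$ is at most $\sigma_k^2$ almost surely. Then, with an absolute constant $C'$,
\[
 \ez\|F-\ez F\|\le C'\al^{-1/2}\max_{1\le k\le d}\sigma_k\sqrt{\ln(k+1)}.
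\]
\end{cor}

Let us compare these results with earlier work. For scalar functions of a classical diffusion, \eqref{convex} can be derived by rearrangement from the isoperimetric inequality of Bakry and Ledoux \cite{BL}, which uses the chain rule. Without the chain rule, the order $\sqrt p$ for $p\ge2$ was obtained under the $\Ga_2$-condition in two cases: by Junge and Zeng \cite{JZ2} for semigroups given by group cocycles, and by Huang and Tropp \cite{HT} for matrix-valued functions of a classical Markov process. For general semigroups, Junge and Wang \cite{JW} obtained the order $p$ from a spectral gap. Gao, Junge, Xu and Zhang \cite{GJXZ} recently obtained the order $\sqrt p$, $p\ge2$, from a modified logarithmic Sobolev inequality (MLSI). Their theorem does not cover ours, because the curvature gives no lower bound on the MLSI constant; see \cite{Mu,KLMP} and Example \ref{three}. Writing $L_p$PI for the Poincar\'e inequality with constant of order $\sqrt p$, the picture is now
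\[
 \Ga_2\text{-condition}\ \Longrightarrow\ \eqref{convex}\ \Longrightarrow\ L_p\text{PI}\ \Longleftarrow\ \text{MLSI}.
\]
To our knowledge, \eqref{convex} is new even for finite Markov chains. By \cite[Sections 4 and 5]{JZ}, it applies to
\begin{itemize}
\item the free group factors, noncommutative tori and $q$-Gaussian algebras, with $\al=1$;
\item the generalized Walsh systems and the Heisenberg groups over $\mathbb Z_n$, with $\al=\frac{n+2}{2n}$;
\item tensor products and free products of such examples.
\end{itemize}

Our proofs use no martingales, and so bypass \cite[Problem 1.5]{JZ}. To prove Theorem \ref{main} we test $x$ against a density $0\le\rho\le1$ and spread $\rho$ out to the heights $1/2,1/4,\dots$ by solving a sequence of obstacle problems. A single step of this kind is known in potential theory as partial balayage \cite{GR}. It was recently applied to Riesz transforms by Ouyang, Spector and Stockdale \cite{OSS}, and extended to commutative sub-Markovian semigroups in \cite{CJLL}. We need a noncommutative version, and the Gaussian variable comes out of the iteration. Theorem \ref{mom} rests on older ideas: \eqref{low} follows Ledoux's duality argument \cite{Le}, and \eqref{high} adapts the semigroup argument of \cite{HT}.

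Section 1 contains the calculus for gradient forms. Section 2 constructs the balayage. The two theorems and Corollary \ref{dev} are proved in Section 3. Section 4 gives the examples and the application to random matrices.

\section{Gradient forms and the $\Ga_2$-condition}
Replacing $A$ by $A/\al$ replaces $\Ga$ by $\Ga/\al$. We therefore \emph{assume $\al=1$ in Sections 1--3}.

For $z\in L_1(\N)$ and $0\le t\le1$, put $\|z\|_{(t)}=\int_0^t\mu_s(z)\,ds$, where $\mu_s(z)$ are the generalized singular numbers \cite{FK}. For $t>0$ this is a norm, dominated by $\|z\|_1$. We use the standard formulas
\begin{equation}\label{kf}
 \|z\|_{(t)}=\inf_{r\ge0}\big\{rt+\tau(|z|-r)_+\big\},\qquad
 \tau(|z|-r)_+=\sup_{0\le t\le1}\big\{\|z\|_{(t)}-rt\big\},
\end{equation}
the second for $r\ge0$. Since $\mu_t(z)\le\|z\|_{(t)}/t$, we have
\begin{equation}\label{cheb}
 \Prob\big(|z|>\|z\|_{(t)}/t\big)\le t.
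\end{equation}
Also $\|ze\|_1\le\|z\|_{(t)}$ for every projection $e$ with $\tau(e)\le t$. For self-adjoint $z$, treating $z_+$ and $z_-$ separately gives
\begin{equation}\label{dual}
 \|z\|_{(t)}\le2\sup\{|\tau(\rho z)|:0\le\rho\le1,\ \tau(\rho)\le t\}.
\end{equation}

Let $\F=\Dom(A^{1/2})$ with the graph norm, let $\E(x,y)=\tau((A^{1/2}x)^*A^{1/2}y)$, and write $\E(x)=\E(x,x)$. By \cite{DL}, $\B=\F\cap\N$ is a $*$-algebra which is dense in $\F$. The precise definition of $\Ga$ is
\[
 2\tau(\Ga(x,y)z)=\E(x,yz)+\E(xz^*,y)-\E(y^*x,z),\qquad x,y,z\in\B.
\]
It extends to a continuous positive sesquilinear map $\F\times\F\to L_1(\N)$ with $\tau(\Ga(x,y))=\E(x,y)$; see \cite[Section 9]{CS} and \cite[Section 3]{JZ}. By the Powers--St{\o}rmer inequality, $x\mapsto\Ga(x)^{1/2}$ is continuous from $\F$ to $L_2(\N)$. For $2\le p\le\infty$, the functional $\|\Ga(\cdot)^{1/2}\|_p$ is a supremum of continuous seminorms $\tau(w\Ga(\cdot))^{1/2}$ with $w\in\N_+$. It therefore obeys the triangle inequality for $\F$-valued integrals.

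Differentiating $s\mapsto\tau(|T_sx|^2\,T_{h-s}z)$ for $x,z\in\N$ gives
\begin{equation}\label{var}
 T_h(|x|^2)-|T_hx|^2=2\int_0^hT_{h-s}\Ga(T_sx)\,ds.
\end{equation}
Put $\Ga_h(x,y)=\frac1{2h}\big(T_h(x^*y)-T_h(x^*)y-x^*T_h(y)+x^*y\big)$. Then
\begin{equation}\label{gh}
 \Ga_h(x,x)=\frac1h\int_0^hT_{h-s}\Ga(T_sx)\,ds+\frac{|x-T_hx|^2}{2h}
\end{equation}
for $x\in\B$, and by continuity for $x\in\F$. On $\F$ we have $\|x-T_hx\|_2^2=o(h)$. Hence, by polarization, $\Ga_h(x,y)\to\Ga(x,y)$ in $L_1(\N)$ as $h\to0$.

The following is a version of the derivation of Cipriani and Sauvageot \cite{CS}; the finite time bimodules in its proof are also used in \cite{GJXZ}. We write $L_x,R_x$ for the left and right actions of $x$, and $\phi^{[1]}(a,b)=\int_0^1\phi'(\theta a+(1-\theta)b)\,d\theta$ for the divided difference. Inner products are conjugate linear in the first variable.

\begin{lemma}\label{bim}
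There are a Hilbert space $\Ha$ with commuting unital left and right $*$-actions of $\N$, an antiunitary involution $J$ with $J(a\zeta b)=b^*(J\zeta)a^*$, and a linear map $\partial:\B\to\Ha$ with $J\partial x=\partial(x^*)$, such that:
\begin{enumerate}
\item $\langle\partial x,(\partial y)z\rangle=\tau(\Ga(x,y)z)$ for $x,y\in\B$ and $z\in\N$;
\item $q(\partial u)q=0$ if $u\in\B$ and $q\in\N$ is a projection with $qu=uq=0$;
\item if $x\in\B$ is self-adjoint and $\phi\in C^1(\rz)$, then $\phi(x)\in\B$ and $\partial\phi(x)=\phi^{[1]}(L_x,R_x)\partial x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Ha_h$ be the Hilbert space obtained from the algebraic tensor product $\N\otimes\N$ with $\langle a\otimes b,c\otimes d\rangle=\tau(b^*T_h(a^*c)d)$. Define
\[
 x(a\otimes b)y=xa\otimes by,\qquad J(a\otimes b)=-b^*\otimes a^*,\qquad
 \partial_hx=\frac{x\otimes1-1\otimes x}{\sqrt{2h}}.
\]
The symmetry of $T_h$ makes $J$ antiunitary. Direct computation gives (2), and (1) with $\Ga_h$ in place of $\Ga$, for all elements of $\N$. The formula in (3) holds for $\partial_h$ because $\phi(L_x)-\phi(R_x)=\phi^{[1]}(L_x,R_x)(L_x-R_x)$. Since $\|\partial_hx\|^2=h^{-1}\tau(x^*(x-T_hx))$, an element $x\in\N$ lies in $\B$ exactly when $\sup_h\|\partial_hx\|<\infty$. In particular $\phi(x)\in\B$ in (3). Now take $\Ha$ to be an ultraproduct of the spaces $\Ha_{1/n}$ along a free ultrafilter. Property (1) follows from $\Ga_h\to\Ga$ in $L_1(\N)$, and continuous functional calculus commutes with the ultraproduct.
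\end{proof}

We shall not need the actions to be normal. For $\zeta\in\Ha$, let $\|\zeta\|_\rc\in[0,\infty]$ be the least $c$ such that $\|\zeta z\|\le c\|z\|_2$ and $\|z\zeta\|\le c\|z\|_2$ for all $z\in\N$. Then $\|J\zeta\|_\rc=\|\zeta\|_\rc$ and $\|a\zeta b\|_\rc\le\|a\|_\infty\|b\|_\infty\|\zeta\|_\rc$. For self-adjoint $y\in\B$ we have $\|\partial y\|_\rc=\|\Ga(y)^{1/2}\|_\infty$.

\begin{lemma}\label{cs}
Let $x\in\B$ be self-adjoint and $D=\Ga(x)^{1/2}$. If $e\in\N$ is a projection and $\zeta\in\Ha$ satisfies $e^\perp\zeta e^\perp=0$, then
\begin{align}
 |\langle\partial x,\zeta\rangle|^2&\le2\,\|\zeta\|^2\,\tau(e\Ga(x)),\label{cs2}\\
 |\langle\partial x,\zeta\rangle|&\le2\,\|\zeta\|_\rc\,\|D\|_{(\tau(e))}.\label{cs1}
\end{align}
Moreover, for $y\in\B$, $1\le p\le2$ and $1/p+1/p'=1$,
\begin{equation}\label{hol}
 |\E(x,y)|\le\|D\|_p\,\|\Ga(y)^{1/2}\|_{p'}.
\end{equation}
\end{lemma}
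\begin{proof}
We have the orthogonal decomposition $\zeta=\zeta e+e\zeta e^\perp$, and $\|(\partial x)e\|^2=\|e\,\partial x\|^2=\tau(e\Ga(x))$. This gives \eqref{cs2}.

For any $\xi\in\Ha$ and any positive $w$ invertible in $e\N e$,
\begin{equation}\label{wcs}
 |\langle\partial x,\xi e\rangle|=|\langle(\partial x)w^{-1/2},\xi w^{1/2}\rangle|\le\tau(w^{-1}|De|^2)^{1/2}\,\|\xi w^{1/2}\|.
\end{equation}
Take $w=\min(|De|,n)+e/n$ and let $n\to\infty$. Since $D\in L_2(\N)$, we get $|\langle\partial x,\xi e\rangle|\le\|\xi\|_\rc\|De\|_1$. Now $|\langle\partial x,e\zeta e^\perp\rangle|=|\langle\partial x,e^\perp(J\zeta)e\rangle|$, so the choices $\xi=\zeta$ and $\xi=e^\perp J\zeta$ give \eqref{cs1}.

Finally, use \eqref{wcs} with $e=1$, $\xi=\partial y$ and $w=(\min(D,n)+1/n)^{2-p}$. H\"older's inequality gives $\|\xi w^{1/2}\|^2\le\|w\|_{p/(2-p)}\|\Ga(y)\|_{p'/2}$, and \eqref{hol} follows as $n\to\infty$.
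\end{proof}

For $\eps>0$ we write
\[
 G_\eps=(1+\eps A)^{-1}=\frac1\eps\int_0^\infty e^{-s/\eps}T_s\,ds.
\]
This map is positive, unital and $\tau$-symmetric, and it sends $\N$ into $\B$. The curvature enters the proof of Theorem \ref{main} only through the next lemma. The point of \eqref{boch} is that $b$ appears there only in the mixed term $\Ga(b,y)$. This will let us measure different parts of $\partial b$ in different norms.

\begin{lemma}\label{curv}
Under \eqref{GE}, every self-adjoint $z\in\N$ satisfies
\begin{equation}\label{rev}
 \Ga(T_sz)\le\frac{K}{e^{2s}-1}\,T_s(z^2),\qquad s>0.
\end{equation}
Suppose that $K=1$, let $b\in\B$ be self-adjoint, and put $y=G_\eps b$. Then
\begin{align}
 \|\partial y\|_\rc&\le\sqrt{\pi/(2\eps)}\,\|b\|_\infty,\label{lip}\\
 \Ga(y)&\le G_\eps\big(2\Rea\Ga(b,y)-(1+2\eps)\Ga(y)\big),\label{boch}\\
 \Ga(y)&\le(1+2\eps)^{-1}G_\eps\Ga(b).\label{res}
\end{align}
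\end{lemma}
\begin{proof}
By \eqref{GE}, $T_{s-r}\Ga(T_rz)\ge K^{-1}e^{2(s-r)}\Ga(T_sz)$ for $0<r<s$. Inserting this in \eqref{var} gives \eqref{rev}. For $K=1$ it follows that $\|\Ga(T_sb)^{1/2}\|_\infty\le(2s)^{-1/2}\|b\|_\infty$, and integration in $s$ gives \eqref{lip}.

Let $v\in\N_+$ and $w=G_\eps v$. Since $Ay=(b-y)/\eps\in\F$, the map $s\mapsto T_sy$ is differentiable at $0$ in $\F$. Since $Aw=(v-w)/\eps\in\N$, the map $s\mapsto T_sw$ is weak* differentiable at $0$. The inequality $\tau(w\Ga(T_sy))\le e^{-2s}\tau(T_s(w)\Ga(y))$ is an equality at $s=0$. Comparing derivatives there,
\[
 2\tau(w\Ga(y))+\tau(A(w)\Ga(y))\le2\Rea\tau(w\Ga(Ay,y)).
\]
We multiply by $\eps$ and substitute the formulas for $Ay$ and $Aw$. This yields
\[
 \tau(v\Ga(y))\le2\Rea\tau(w\Ga(b,y))-(1+2\eps)\tau(w\Ga(y)),
\]
which is \eqref{boch}. Finally, \eqref{res} follows from \eqref{boch} and $\Ga(b-(1+2\eps)y)\ge0$.
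\end{proof}

\section{Noncommutative partial balayage}
In this section we fix $\eps>0$ and write $G=G_\eps$. We denote by $s(u)$ the support projection of a positive element $u$. The first lemma needs no curvature.

\begin{lemma}\label{obst}
Let $\nu\in\N_+$ and $\theta>0$. There is $\nu'\in\N$ such that $u=G(\nu-\nu')$ is positive and
\[
 \theta\,s(u)\le\nu'\le\theta1.
\]
\end{lemma}
\begin{proof}
The set $I=\{a\in\N:0\le a\le\theta1\}$ is convex, closed and bounded in $L_2(\N)$. Hence the continuous convex function $a\mapsto\|G^{1/2}(\nu-a)\|_2^2$ has a minimizer $\nu'\in I$. With $u=G(\nu-\nu')$, the first order condition reads $\tau(u(a-\nu'))\le0$ for all $a\in I$. The choice $a=\theta s(u_+)$ gives
\[
 \tau(u_+(\theta-\nu'))+\tau(u_-\nu')\le0.
\]
Each term is the trace of a product of two positive elements. Therefore $u_+(\theta-\nu')=0$ and $u_-\nu'=0$.

For $h>0$,
\[
 \tau(u_-(u-T_hu))=\tau(u_-T_hu_-)-\|u_-\|_2^2-\tau(u_-T_hu_+)\le0.
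\]
As $u\in\Dom(A)$, this implies $\tau(u_-Au)\le0$. Consequently
\[
 0\le\tau(u_-\nu)=\tau(u_-(\nu-\nu'))=\tau(u_-(u+\eps Au))\le-\|u_-\|_2^2,
\]
so $u\ge0$. Now $s(u)(\theta-\nu')=0$, and thus $\nu'=\theta s(u)+s(u)^\perp\nu's(u)^\perp\ge\theta s(u)$.
\end{proof}

Iterating the lemma produces a weight which is a sum of layers. Each layer has two upper bounds, and we will use both.

\begin{prop}\label{weight}
Assume the $\Ga_2$-condition, and let $0\le\rho\le1$. There are $v_k\in\N_+$, $k\ge1$, with
\begin{equation}\label{layers}
 v_k\le2^{-k}1\quad\text{and}\quad v_k\le G\rho,
\end{equation}
such that $v=\sum_{k\ge1}v_k$ satisfies, for every self-adjoint $y\in\B$,
\begin{equation}\label{wineq}
 |\E(G\rho,Gy)|^2\le\frac{2\tau(\rho)}{\eps(1+2\eps)}\,\tau(v\Ga(y)).
\end{equation}
\end{prop}
\begin{proof}
Put $\nu_0=\rho$. For $k\ge1$, apply Lemma \ref{obst} to $\nu_{k-1}$ with $\theta=2^{-k}$. We obtain $\nu_k$ and $u_k=G(\nu_{k-1}-\nu_k)\ge0$ with
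\[
 2^{-k}s(u_k)\le\nu_k\le2^{-k}1.
\]
Since $\nu_k\to0$ in $L_2(\N)$, the series $\sum_ku_k$ converges to $G\rho$ in $\F$. In particular $\sum_k\tau(u_k)=\tau(\rho)$. The elements $v_k=G\nu_k=G\rho-u_1-\dots-u_k$ satisfy \eqref{layers}. Moreover,
\[
 \eps\E(u_k)\le\tau(u_k(u_k+\eps Au_k))=\tau(u_k(\nu_{k-1}-\nu_k))\le(2^{-k+1}-2^{-k})\tau(u_k).
\]

By Lemma \ref{bim}(2), we may apply \eqref{cs2} with $\zeta=\partial u_k$ and $e=s(u_k)$. Together with \eqref{res}, this gives
\begin{align*}
 |\E(u_k,Gy)|^2&\le\frac2\eps\,2^{-k}\tau(u_k)\,\tau(s(u_k)\Ga(Gy))\\
 &\le\frac2\eps\,\tau(u_k)\,\tau(\nu_k\Ga(Gy))\le\frac{2\tau(u_k)}{\eps(1+2\eps)}\,\tau(v_k\Ga(y)).
\end{align*}
Take square roots, sum over $k$, and use the Cauchy--Schwarz inequality.
\end{proof}

\section{Poincar\'e type inequalities and applications}
\subsection{The Maurey--Pisier inequality}
Let $\eta$ be a random variable with $\pz(\eta=\sqrt k)=2^{-k}$ for $k\ge1$. We first prove the inequality with $\eta$ in place of $g$. Norms and distributions of tensor products refer to the trace $\ez\otimes\tau$.

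\begin{prop}\label{sub}
Assume the $\Ga_2$-condition. There is an absolute constant $C_0$ such that, for all self-adjoint $x\in\F$ and $0<t\le1$,
\[
 \|x-Ex\|_{(t)}\le C_0\,\|\eta\otimes\Ga(x)^{1/2}\|_{(t)}.
\]
\end{prop}
\begin{proof}
Both sides are continuous on $\F$, and $\Ga(x-Ex)=\Ga(x)$. So we may assume that $x\in\B$, $Ex=0$ and $x\ne0$. Put
\[
 D=\Ga(x)^{1/2},\qquad \la=\|x\|_{(t)}/t,\qquad m=\|\eta\otimes D\|_{(t)}/t.
\]
We must show that $\la\le C_0m$. From $\eta\ge1$ and \eqref{cheb},
\begin{equation}\label{m}
 \|D\|_{(t)}\le tm,\qquad \Prob(D>m)\le\sum_{k\ge1}2^{-k}\Prob(kD^2>m^2)\le t.
\end{equation}

\emph{Step 1: truncation.} Let $\beta(0)=0$ and
\[
 \beta'(s)=2\Big(1-\frac{|s|}{2\la}\Big)_+-\Big(1-\frac{|s|}{\la}\Big)_+.
\]
Then $\beta(s)=s$ on $[-\la,\la]$ and $|\beta|\le3\la/2$. The function $(1-|s|)_+$ is the Fourier transform of a probability density, so $\beta'(s)=\int e^{irs}\psi(r)\,dr$ with $\|\psi\|_1\le3$. Put $b=\beta(x)$ and $f=x-b$. By Lemma \ref{bim}(3), $\partial f=(1-M)\partial x$, where $M=\beta^{[1]}(L_x,R_x)$ is self-adjoint and
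\[
 M\zeta=\int_\rz\int_0^1e^{i\theta rx}\,\zeta\,e^{i(1-\theta)rx}\,d\theta\,\psi(r)\,dr.
\]
It follows that $\|(1-M)\zeta\|_\rc\le4\|\zeta\|_\rc$.

Let $e=1_{(\la,\infty)}(|x|)$. By \eqref{cheb}, $\tau(e)\le t$. The projection $L_{e^\perp}R_{e^\perp}$ commutes with $L_x$ and $R_x$, and on its range both have norm at most $\la$. Since $\beta^{[1]}=1$ on $[-\la,\la]^2$, we have $e^\perp((1-M)\zeta)e^\perp=0$. Therefore \eqref{cs1} gives
\begin{equation}\label{df}
 |\langle\partial f,\zeta\rangle|=|\langle\partial x,(1-M)\zeta\rangle|\le8tm\,\|\zeta\|_\rc,\qquad\zeta\in\Ha.
\end{equation}

\emph{Step 2: the large part.} Let $z\in\N$ be a self-adjoint contraction. By \eqref{df} and \eqref{rev},
\[
 |\tau(z(f-Ef))|=\Big|\int_0^\infty\E(f,T_sz)\,ds\Big|\le8tm\int_0^\infty\frac{ds}{\sqrt{e^{2s}-1}}=4\pi tm.
\]
Hence
\begin{equation}\label{f}
 \|f-Ef\|_1\le4\pi tm.
\end{equation}

\emph{Step 3: the weight.} Let $0\le\rho\le1$ with $\tau(\rho)\le t$, and let $\eps>0$. Take $v=\sum_kv_k$ from Proposition \ref{weight}, and put $w_k=G_\eps v_k$ and $w=G_\eps v$. By \eqref{layers},
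\[
 0\le w_k\le2^{-k}1,\qquad w_k\le G_\eps^2\rho,\qquad 0\le w\le1.
\]
Let $q=1_{[0,m]}(D)$ and $q_k=1_{[0,m^2]}(kD^2)$. Then $D^2q\le D^2q_k+m^2q_k^\perp$. For a number $a>0$ there are at most $m^2/a$ integers $k\ge1$ with $ka\le m^2$, so $\sum_kD^2q_k\le m^21$. Using the two upper bounds for $w_k$ and then \eqref{m}, we find
\begin{equation}\label{wD}
 \tau(wD^2q)\le\sum_{k\ge1}\tau\big(G_\eps^2(\rho)D^2q_k\big)+m^2\sum_{k\ge1}2^{-k}\tau(q_k^\perp)\le2tm^2.
\end{equation}

\emph{Step 4: the bounded part.} Put $y=G_\eps b$ and $\zeta=(\partial y)w$. By \eqref{lip} and $\|b\|_\infty\le3\la/2$, we have $\|\zeta\|_\rc\le2\la\eps^{-1/2}$. By \eqref{boch},
\begin{equation}\label{vy}
 \tau(v\Ga(y))\le2\Rea\langle\partial b,\zeta\rangle-(1+2\eps)\|(\partial y)w^{1/2}\|^2.
\end{equation}
We decompose
\[
 \partial b=(\partial x)q+(\partial x)q^\perp-\partial f.
\]
Since $\|(\partial x)qw^{1/2}\|^2=\tau(wD^2q)$, the first term satisfies
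\[
 2|\langle(\partial x)q,\zeta\rangle|\le\frac{\tau(wD^2q)}{1+2\eps}+(1+2\eps)\|(\partial y)w^{1/2}\|^2.
\]
For the second term we apply \eqref{cs1} to the vector $\zeta q^\perp$ and the projection $q^\perp$, which has trace at most $t$. For the third we use \eqref{df}. Together,
\[
 |\langle(\partial x)q^\perp,\zeta\rangle|+|\langle\partial f,\zeta\rangle|\le10tm\|\zeta\|_\rc\le20tm\la\eps^{-1/2}.
\]
Thus \eqref{vy} and \eqref{wD} give
\[
 \tau(v\Ga(y))\le\frac{2tm^2}{1+2\eps}+\frac{40tm\la}{\sqrt\eps},
\]
and \eqref{wineq} yields
\[
 |\E(G_\eps\rho,G_\eps^2b)|\le\frac{2tm}{\eps^{1/2}(1+2\eps)}+\frac{9t\sqrt{m\la}}{\eps^{3/4}(1+2\eps)^{1/2}}.
\]
Both terms are integrable over $\eps\in(0,\infty)$. Since $2\int_0^\infty a(1+\eps a)^{-3}d\eps=1$ for $a>0$, the spectral theorem gives
\begin{equation}\label{b}
 |\tau(\rho(b-Eb))|=2\Big|\int_0^\infty\E(G_\eps\rho,G_\eps^2b)\,d\eps\Big|\le C_1t\big(m+\sqrt{m\la}\big)
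\end{equation}
with an absolute constant $C_1$.

\emph{Step 5: conclusion.} We have $x=(f-Ef)+(b-Eb)$. By \eqref{f}, \eqref{b} and \eqref{dual},
\[
 \la\le(4\pi+2C_1)m+2C_1\sqrt{m\la}\le(4\pi+2C_1+2C_1^2)m+\la/2.
\]
Since $\la<\infty$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $\pz(\eta>r)\le2^{1-r^2}$ and $\ln2>1/2$. Hence there is an absolute constant $c\ge1$ with $\pz(\eta>r)\le c\,\pz(|g|>r)$ for all $r\ge0$. The same comparison then holds between the tails of $\eta\otimes\Ga(x)^{1/2}$ and $|g|\otimes\Ga(x)^{1/2}$. Put $z=x-Ex$ and $Z=cC_0\,g\otimes\Ga(x)^{1/2}$. Proposition \ref{sub} and the first formula in \eqref{kf} give
\begin{equation}\label{submaj}
 \|z\|_{(t)}\le\|Z\|_{(t)},\qquad0\le t\le1.
\end{equation}
The distribution of $Z$ is symmetric. By the second formula in \eqref{kf}, for $r\ge0$ and either sign,
\[
 \tau(\pm z-r)_+\le\ez\tau(|Z|-r)_+=2\,\ez\tau(\pm Z-r)_+\le\ez\tau(\pm2Z-r)_+.
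\]
Every convex function on $\rz$ is an affine function plus a positive mixture of the functions $(\pm s-r)_+$ with $r\ge0$. Since $z$ and $Z$ both have mean zero, \eqref{convex} follows with $C=2cC_0$. For the last assertion take $\Phi(s)=|s|^p$ and use $\|g\|_p\le\sqrt p$.
\end{proof}

\begin{rem}
By \eqref{submaj}, the inequality also holds in the norm of every fully symmetric space. If $x=x_1+ix_2$ with $x_1,x_2$ self-adjoint, then $2\Ga(x_1)+2\Ga(x_2)=\Ga(x)+\Ga(x^*)$. So \eqref{submaj} extends to all $x\in\F$, with $\Ga(x)+\Ga(x^*)$ in place of $\Ga(x)$ and a larger absolute constant.
\end{rem}

\subsection{Poincar\'e type inequalities with explicit constants}
\begin{proof}[Proof of Theorem \ref{mom}]
For \eqref{low} we may assume $x\in\B$. If $z\in\N$ is self-adjoint, then \eqref{hol} and \eqref{rev} give
\[
 |\tau(z(x-Ex))|\le\int_0^\infty|\E(x,T_sz)|\,ds\le\|\Ga(x)^{1/2}\|_p\,\|z\|_{p'}\int_0^\infty\frac{\sqrt K\,ds}{\sqrt{e^{2s}-1}}.
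\]
This proves \eqref{low}.

Let $p\ge2$ and $\phi(s)=|s|^{p-2}s$. We claim that
\begin{equation}\label{hh}
 \phi^{[1]}(a,b)\le\frac{\kappa_p}2\big(|a|^{p-2}+|b|^{p-2}\big).
\end{equation}
For $p=2$ or $p\ge3$ this holds because $\phi'$ is convex. Suppose $r=p-2\in(0,1)$. If $ab\le0$, then $\phi^{[1]}(a,b)$ is a weighted mean of $|a|^r$ and $|b|^r$. Otherwise we may assume $a>b>0$, and then
\[
 (a-b)(a^r+b^r)-(a^{r+1}-b^{r+1})=a^rb^r(a^{1-r}-b^{1-r})\ge0.
\]
This proves \eqref{hh}. Applying it in the bimodule $\Ha_h$, we get for self-adjoint $y\in\N$
\begin{equation}\label{diss}
\begin{split}
 \frac1h\tau\big(\phi(y)(y-T_hy)\big)&=\langle\partial_hy,\phi^{[1]}(L_y,R_y)\partial_hy\rangle\\
 &\le\kappa_p\tau\big(|y|^{p-2}\Ga_h(y,y)\big)\le\kappa_p\|y\|_p^{p-2}\|\Ga_h(y,y)\|_{p/2}.
\end{split}
\end{equation}
The first and last expressions are continuous on the self-adjoint part of $L_p(\N)$, so the inequality between them holds there.

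Now assume that $\Lambda=\|\Ga(x)\|_{p/2}$ is finite. For $\delta>0$ put $y_t=\delta^{-1}\int_0^\delta T_{t+s}x\,ds$. This is a $C^1$ curve in $L_p(\N)$, and $\|\Ga(y_t)\|_{p/2}\le Ke^{-2t}\Lambda$ by \eqref{GE}. Hence \eqref{gh} gives
\[
 \|\Ga_h(y_t,y_t)\|_{p/2}\le Ke^{-2t}\Lambda+O(h).
\]
The function $\|\cdot\|_p^2$ is continuously differentiable. Letting $h\to0$ in \eqref{diss}, we obtain
\[
 -\frac d{dt}\|y_t\|_p^2=2\|y_t\|_p^{2-p}\,\tau(\phi(y_t)Ay_t)\le2K\kappa_pe^{-2t}\Lambda
\]
when $y_t\ne0$. When $y_t=0$ the derivative vanishes. Since $y_t\to Ex$ in $L_p(\N)$ as $t\to\infty$, integration gives $\|y_0\|_p^2\le\|Ex\|_p^2+K\kappa_p\Lambda$. Letting $\delta\to0$ proves \eqref{high}. Optimality is shown in Example \ref{ou}.
\end{proof}

\begin{rem}
The proof of \eqref{high} uses \eqref{GE} only for the given element $x$. It therefore also covers the hypothesis of \cite[Theorem 3.4]{JZ} for self-adjoint $x$.
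\end{rem}

\subsection{Deviation and transportation inequalities}
\begin{proof}[Proof of Corollary \ref{dev}]
The first inequality is \eqref{convex} for $\Phi(s)=e^s$. Suppose that $\Lambda=\|\Ga(x)\|_\infty$ is finite, and put $z=x-Ex$. By Theorem \ref{main}, $z\in L_p(\N)$ for all $p<\infty$. For $\theta\in\rz$ and $p\ge3$, we apply \eqref{high} to $1+\theta z/p$ and get
\[
 \tau(|1+\theta z/p|^p)\le(1+\theta^2\Lambda/p)^{p/2}\le e^{\theta^2\Lambda/2}.
\]
By Fatou's lemma, $\tau(e^{\theta z})\le e^{\theta^2\Lambda/2}$. The deviation inequality follows from Chebyshev's inequality. Finally, let $x$ be bounded with $\Lambda\le1$. The variational formula for entropy \cite[Lemma 3.17]{JZ} gives
\[
 \theta\tau(\rho z)\le\tau(\rho\ln\rho)+\ln\tau(e^{\theta z})\le\tau(\rho\ln\rho)+\theta^2/2.
\]
Take $\theta=\tau(\rho z)$, and note that $\tau(\rho z)=\tau((\rho-E\rho)x)$.
\end{proof}

\section{Examples and application to random matrices}
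\subsection{Optimality}
\begin{exam}[Ornstein--Uhlenbeck semigroup]\label{ou}
Let $\N=L_\infty(\rz\times[0,1],\gamma\otimes d\omega)$, with the Ornstein--Uhlenbeck semigroup acting in the first variable $s$. Then $\Ga(x)=|\partial_sx|^2$ and $\al=1$. Given $0\le a\in L_2[0,1]$, the function $x(s,\omega)=s\,a(\omega)$ satisfies $Ex=0$ and $\Ga(x)^{1/2}=a$. Thus $x-Ex$ has exactly the distribution of $g\,\Ga(x)^{1/2}$.

Next, the function $x=1+\delta s$ has $\Ga(x)=\delta^2$ and $\|x\|_p^2=1+(p-1)\delta^2+o(\delta^2)$. So $\kappa_p$ cannot be replaced by a number smaller than $p-1$. The function $x=s$ and the densities $\rho=e^{\theta s-\theta^2/2}$ show that the constants in the deviation and transportation inequalities are optimal.
\end{exam}

\begin{exam}[Conditional expectation]\label{ce}
Let $A=I-E$ on $L_\infty[0,1]$, where $E$ is the integral. The $\Ga_2$-condition holds with $\al=1/2$ by \cite[Example 3.11]{JZ}. Let $x=1_{[0,\delta]}$. Then $\Ga(x)/\al=(x-\delta)^2+\delta(1-\delta)$, which equals $1-\delta$ on $[0,\delta]$ and $\delta$ elsewhere. For $\Phi(s)=(s-r)_+$ with $0<r<1-\delta$, inequality \eqref{convex} reads
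\[
 \delta(1-\delta-r)\le\delta\,\ez\big(C\sqrt{1-\delta}\,g-r\big)_++(1-\delta)\,\ez\big(C\sqrt\delta\,g-r\big)_+.
\]
Divide by $\delta$, let $\delta\to0$, and then let $r\to0$. We find $1\le C\,\ez g_+$, that is, $C\ge\sqrt{2\pi}$.
\end{exam}

\begin{exam}[Curvature without MLSI]\label{three}
This example is due to M\"unch \cite{Mu}; its Bakry--\'Emery curvature is discussed in \cite{KLMP}. Consider the birth and death chain on $\{1,2,3\}$ with rates $q_{12}=\delta$, $q_{21}=10$, $q_{23}=1$ and $q_{32}=20$. Its invariant measure is proportional to $(1,\delta/10,\delta/200)$. For real $f$, put $u=f(2)-f(1)$ and $v=f(3)-f(2)$. With $2\Ga_2(f)=2\Ga(Af,f)-A\Ga(f)$, the values at the three points are
\[
\begin{array}{c|c|c}
 &2\Ga(f)&4\Ga_2(f)\\ \hline
 1&\delta u^2&\delta\big((30+\delta)u^2-2uv+v^2\big)\\
 2&10u^2+v^2&(90+30\delta)u^2-40uv+51v^2\\
 3&20v^2&20(10u^2-20uv+23v^2)
\end{array}
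\]
Hence $\Ga_2\ge3\Ga$, and our results hold uniformly in $\delta$. On the other hand, let $\ell=\ln(1/\delta)$ and $f=(\delta,1,\ell)$. As $\delta\to0$, the entropy of $f$ is of order $\delta\ell^2$, while $\E(f,\ln f)$ is of order $\delta\ell\ln\ell$. So the MLSI constant tends to $0$.
\end{exam}

\subsection{Random matrices}
\begin{proof}[Proof of Corollary \ref{mat}]
Let $T_t$ act entrywise on $L_\infty(\Omega)\otimes M_d$. For $\xi\in\mathbb C^d$ we have $\langle\xi,\Ga(F)\xi\rangle=\sum_l\Ga((F\xi)_l)$. As observed in \cite{HT}, the $\Ga_2$-condition therefore passes from scalar functions to matrices. Put
\[
 S=C\al^{-1/2}\max_k\sigma_k\sqrt{\ln(k+1)},
\]
and apply Theorem \ref{main} with $\Phi(s)=(|s|-2S)_+$. The normalization of the trace cancels. Since $\ez(|g|-r)_+\le e^{-r^2/2}$ for $r\ge0$, we obtain
\begin{align*}
 \ez\|F-\ez F\|&\le2S+\ez\operatorname{Tr}\Phi(F-\ez F)
 \le2S+\sum_{k\ge1}\ez\Big(\frac{S|g|}{\sqrt{\ln(k+1)}}-2S\Big)_+\\
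 &\le2S+\frac{S}{\sqrt{\ln2}}\sum_{k\ge1}\frac1{(k+1)^2}\le3S.\qedhere
\end{align*}
\end{proof}

For a Gaussian series $F=\sum_ig_ia_i$ with Hermitian coefficients, one may take for $\sigma_k^2$ the eigenvalues of $\sum_ia_i^2$ in decreasing order. The diagonal matrix with independent entries $\sigma_kg_k$ shows that the bound is optimal, up to an absolute constant, for every decreasing sequence $(\sigma_k)$.

\end{document}
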